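# Conformal homeomorphisms of equiregular sub-Riemannian manifolds are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 1-quasiconformal homeomorphism between equiregular sub-Riemannian manifolds of dimension at least two is a smooth conformal diffeomorphism. This was conjectured by Capogna, Citti, Le Donne and Ottazzi. The conclusion also holds for conformal homeomorphisms with merely integrable horizontal derivatives, which extends Tang's regularity theorem for CR 3-manifolds to every dimension and step. We also extend Tang's extremality theorem to all compact Heisenberg manifolds and determine exactly when the extremal map is unique.

## 1. Introduction

Tang [Ta] proved two main theorems on strongly pseudoconvex CR 3-manifolds. The first says that a conformal homeomorphism with $L^1_{loc}$ horizontal derivatives between locally embeddable ones is smooth. The second says that, on CR circle bundles over flat tori, an affine stretch minimizes the maximal dilatation among homotopic $C^2$ homeomorphisms. We strengthen both.

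### Regularity

A sub-Riemannian manifold is a connected smooth manifold $M$ with a bracket-generating subbundle $H\subset TM$ and a smooth inner product on $H$. Its Carnot–Carathéodory distance is denoted by $d$. It is *equiregular* if, for each $j$, the brackets of length at most $j$ of horizontal fields span a subbundle $H^j$.

A diffeomorphism $f:M\to N$ is *conformal* if $df$ maps each horizontal space onto the horizontal space of $N$ by a similarity. A homeomorphism is *quasiconformal* if
$$H_f(x)=\limsup_{r\to0}\frac{\sup\{d(f(x),f(y)):d(x,y)\le r\}}{\inf\{d(f(x),f(y)):d(x,y)\ge r\}}$$
is bounded. It is *1-quasiconformal* if in addition $H_f=1$ almost everywhere.

We call a homeomorphism *weakly conformal* if there is a locally integrable field of linear maps $A(x):H_xM\to H_{f(x)}N$ with two properties. First,
$$X(v\circ f)=dv(AX)\tag{1.1}$$
in the sense of distributions, for all smooth functions $v$ and smooth horizontal fields $X$. Second, $A=\lambda O$ almost everywhere, with $\lambda\ge0$ and $O$ an isometric isomorphism. Tang's maps satisfy this by [Ta, Theorem 2.2].

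**Theorem A.** *Let $f:M\to N$ be a homeomorphism between equiregular sub-Riemannian manifolds of dimension $n\ge2$. The following are equivalent.*

*(a) $f$ is weakly conformal.*

*(b) $f$ is locally 1-quasiconformal.*

*(c) $f$ is a conformal $C^\infty$ diffeomorphism.*

**Previous results.** The implication (b)⇒(c) is due to Gehring [Ge] and Reshetnyak [Re] in $\mathbb R^n$, and to Ferrand [Fe] on Riemannian manifolds. After work of Korányi–Reimann [KR], Pansu [Pa] and Tang, it was proved for all Carnot groups by Capogna and Cowling [CC].

Capogna, Citti, Le Donne and Ottazzi [CCLO] proved it for contact manifolds. They also proved it for equiregular manifolds of Hausdorff dimension $Q$, *assuming* horizontal $C^{1,\alpha}$ and $W^{2,2}$ estimates for the $Q$-Laplacian. In their introduction they conjectured the unconditional statement. Citti and Mukherjee [CM] later established the $C^{1,\alpha}$ theory in step two. To my knowledge, both that theory and the conjecture have remained open in higher step.

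Theorem A proves the conjecture in every step. The tangent groups may vary from point to point.

The theorem fails for $n=1$. It also fails if the rank of $H$ may drop: the homeomorphism $(x,y)\mapsto(x|x|/2,y)$ from the Grushin plane, with frame $\partial_x,x\partial_y$, to the Euclidean plane is conformal off a line but is not $C^2$.

**Method.** We do not prove regularity of general $Q$-harmonic functions. Every blow-up of $f$, even with moving base points, is an entire 1-quasiconformal map of Carnot groups, and hence is affine. So on every small ball the horizontal differential of $f$ is close in the mean to a nonzero constant, relative to the size of that constant (§3). This permits linearization of the $Q$-Laplace equation at every point and every small scale. Linear hypoelliptic estimates then give smoothness (§4). The implication (a)⇒(b) is proved in §5, and (c)⇒(a) is immediate.

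### Extremality

Let $V=\mathbb C^k$, let $J$ be multiplication by $i$, and put $\Omega(z,z')=\langle Jz,z'\rangle$. The Heisenberg group is $\mathbb H=V\times\mathbb R$ with
$$(z,t)(z',t')=(z+z',\,t+t'+\tfrac12\Omega(z,z'))$$
and its standard left-invariant CR structure. Write $\pi(z,t)=z$. For a lattice $\Gamma$, the compact Heisenberg manifold $\Gamma\backslash\mathbb H$ is a CR circle bundle over the flat torus $V/\pi\Gamma$.

Let $f:M=\Gamma\backslash\mathbb H\to M'=\Gamma'\backslash\mathbb H$ be quasiconformal. Let $K_f(x)$ be the ratio of the largest to the smallest singular value of its horizontal differential, and put $K(f)=\operatorname{ess\,sup}K_f$. Call a map *affine* if it lifts to a graded automorphism of $\mathbb H$ followed by a left translation.

**Theorem B.** *Every homeomorphism $M\to M'$ is homotopic to an affine diffeomorphism $f_0$. Let $A_0$ be its horizontal differential, and let $E\subset V$ be the sum of the eigenspaces of $A_0^TA_0$ for the largest and smallest eigenvalues.*

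*(i) Every quasiconformal $f$ homotopic to $f_0$ satisfies*
$$K(f_0)\le\Big(\frac1{\operatorname{vol}M}\int_MK_f^{\,q}\Big)^{1/q}\le K(f),\qquad q=\frac{k+1}{2k+1}.$$

*(ii) If $E+\pi\Gamma$ is dense in $V$, then such an $f$ has $K(f)=K(f_0)$ only if it is $f_0$ followed by a constant rotation of the fibres. This case always holds in dimension three.*

*(iii) Otherwise the homotopy class contains an infinite-dimensional family of smooth contact diffeomorphisms with $K(f)=K(f_0)$.*

Tang's Theorem 4.2, with the lattice acting by left translations, is the inequality $K(f_0)\le K(f)$ for $k=1$ and $C^2$ maps. Uniqueness results for other extremal problems, on domains in the first Heisenberg group, are in [BFP, Ti]. Theorem B is proved in §6, independently of Theorem A.

## 2. Notation and known facts

The graded algebra $\bigoplus_jH^j_x/H^{j-1}_x$ defines the tangent Carnot group $G_x$. Its $j$-th layer is a quotient of $H_x^{\otimes j}$ and carries the quotient Euclidean norm. The resulting volume element on $T_xM$ defines the smooth *Popp measure* $\mu$ [BR]. The Hausdorff dimension is $Q=\sum_j j\dim(H^j/H^{j-1})\ge2$.

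Let $L$ be a graded isomorphism of Carnot algebras with first-layer part $A$. Its norm on the $j$-th layer is at most $\|A\|^j$, where $\|A\|$ is the operator norm. Hence
$$|\det L|\le\|A\|^Q,\quad\text{with equality only if $A$ is a similarity.}\tag{2.1}$$

We write $g_B$ for the $\mu$-mean of $g$ on $B$, and $\|g\|_{q,B}=((|g|^q)_B)^{1/q}$ for the **normalized** $L^q$ norm.

We work in a coordinate neighbourhood $U$ with an orthonormal horizontal frame $X_1,\dots,X_m$. Put $Xu=(X_iu)_i$ and $X^*R=\sum_iX_i^*R_i$, with adjoints taken for $\mu$. Sobolev spaces are horizontal. On the target, the frame is $Y$ and the measure is $\mu'$.

Complete $X$ by iterated brackets to a frame $Z_1,\dots,Z_n$ adapted to the flag $H^j$. Let $s_j$ be the length of $Z_j$, and let $s=\max s_j$. Set
$$\delta_ry=(r^{s_j}y_j)_j,\qquad\Phi_x(y)=\exp\Big(\sum_jy_jZ_j\Big)(x),\qquad\Phi_{x,r}=\Phi_x\circ\delta_r.$$
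The analogous target charts are $\Psi_{x',r}$. All estimates below are uniform for centres in a compact set and sufficiently small radii.

### Geometry

**(G1)** [NSW, Je, HaK] We have $\mu(B(x,r))\asymp r^Q$. There are a cube $\Pi$ centred at $0$ and $\kappa\in(0,1)$ such that
$$B(x,\kappa r)\subset\Phi_{x,r}(\Pi),\qquad\Phi_{x,r}(2\Pi)\subset B(x,r).$$
In coordinates, $C^{-1}|x-y|\le d(x,y)\le C|x-y|^{1/s}$. For $B=B(x,r)$ and $q=1,2$,
$$\|w-w_B\|_{q,B}\le Cr\|Xw\|_{q,B}.$$
For $w\in W_0^{1,2}(B)$ we also have $\|w\|_{2,B}\le Cr\|Xw\|_{2,B}$.

**(G2)** (Nilpotent approximation [Be, ALN].) Let $x_k\to x$ and $r_k\to0$. The pullbacks under $\Phi_{x_k,r_k}$ of $r_kX_i$, $r_k^{-Q}\mu$ and $r_k^{-1}d$ converge to the left-invariant frame $\hat X_i$, the Popp measure and the distance of $G_x$, in exponential coordinates. On compact sets, the fields and densities converge in $C^\infty$ and the distances converge uniformly. Moving centres are allowed because, by equiregularity, the privileged charts $\Phi_x$ depend smoothly on $x$.

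### Linear equations

Let $S$ range over a family of symmetric matrix fields on balls $B=B(x,r)$. Assume that $S\ge cI$ with $c>0$, and that coordinate derivatives of each order are uniformly bounded.

**(L1)** Suppose that $w\in W^{1,2}(B)$ solves $X^*(SXw)=g+e-X^*R$, with $g,e,R\in L^2(B)$. Then there is $h\in w+W^{1,2}_0(B)$ with $X^*(SXh)=g$, and
$$r^{-1}\|w-h\|_{2,B}+\|X(w-h)\|_{2,B}\le C\big(\|R\|_{2,B}+r\|e\|_{2,B}\big).$$
This follows from Lax–Milgram and (G1), by testing with $w-h$.

**(L2)** If $h\in W^{1,2}(B)$ solves $X^*(SXh)=g$ with $g$ smooth, then $h$ is smooth. For every $l$ there are $l'$ and $C_l$ with
$$\|h\circ\Phi_{x,r}\|_{C^l(\Pi)}\le C_l\big(\|h\|_{2,B}+r^2\|g\|_{C^{l'}(B)}\big).$$
This is the interior estimate of Hörmander and Kohn [Hö, Ko] for the rescaled equation on $2\Pi$. Its constants depend only on ellipticity, bounds for finitely many derivatives of the coefficients, and a lower bound in the bracket condition. These are uniform by (G2).

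### Quasiconformal maps

**(Q1)** [HeK, MM, Pa; see also CCLO] A quasiconformal $f$ is locally quasisymmetric. That is, near each point,
$$\frac{d(f(x),f(y))}{d(f(x),f(z))}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)$$
for a homeomorphism $\eta$ of $[0,\infty)$. At almost every $x$ it has a differential $Df(x):G_x\to G_{f(x)}$, which is a graded isomorphism. The first-layer part $A$ lies in $L^Q_{loc}$ and satisfies (1.1). Moreover, $\mu'(f(E))=\int_E|\det Df|\,d\mu$ for Borel sets $E$.

**(Q2)** [CCLO, Theorem 1.3 and Corollary 1.17 of the arXiv version] A quasiconformal $f$ is 1-quasiconformal if and only if $A=\lambda O$ is a similarity almost everywhere. In that case $|\det Df|=\lambda^Q$, the inverse is 1-quasiconformal, and
$$\int|X(v\circ f)|^{Q-2}\langle X(v\circ f),X(\phi\circ f)\rangle\,d\mu=\int|Yv|^{Q-2}\langle Yv,Y\phi\rangle\,d\mu'$$
for $v,\phi\in W^{1,Q}$.

**(Q3)** A 1-quasiconformal homeomorphism from a Carnot group of dimension at least two onto another has constant horizontal differential.

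Indeed, composing with the inverse of one differential reduces this to self-maps. In dimension at least three, [CC] and [CO, Theorem 4.1] show that the map is affine or comes from the action of a rank-one simple group on $G\cup\{\infty\}$. In the latter case it fixes $\infty$, so it is again affine. The case of $\mathbb R^2$ is classical.

**(Q4)** [HKST, Theorem 9.8; Wi, Theorem 1.1] Let $M,N$ have the same Hausdorff dimension $Q$, and let $J_f$ be the volume derivative of a homeomorphism $f:M\to N$. If $f$ has a $Q$-weak upper gradient $g\in L^Q_{loc}$ with $g^Q\le CJ_f$ almost everywhere, then $f$ is locally quasiconformal. The hypothesis of $Q$-bounded geometry in [HKST] holds locally by (G1).

## 3. Blow-up

For a locally integrable vector-valued function $W$, put
$$\operatorname{osc}(W,B)=\frac{\|W-W_B\|_{1,B}}{|W_B|},$$
with value $\infty$ if $W_B=0$. We say that $W$ has *vanishing relative oscillation* if $\operatorname{osc}(W,B(x,r))\to0$ as $r\to0$, locally uniformly in $x$. This condition alone implies neither boundedness nor continuity.

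**Proposition 3.1.** *Let $f$ be 1-quasiconformal on $U$, and let $v$ be smooth on $f(U)$ with $Yv$ nowhere zero. Then $W=X(v\circ f)$ has vanishing relative oscillation.*

*Proof.* Let $x_k\to x\in U$ and $r_k\to0$. It suffices to show that $\operatorname{osc}(W,B(x_k,r_k))\to0$ along a subsequence.

Choose $z_k$ with $d(x_k,z_k)=r_k$, and put
$$\rho_k=d(f(x_k),f(z_k)),\qquad F_k=\Psi_{f(x_k),\rho_k}^{-1}\circ f\circ\Phi_{x_k,r_k}.$$
Let $X^k,Y^k,\mu_k,\mu_k'$ be the rescaled frames and measures. Hats denote their limits from (G2).

The maps $F_k^{\pm1}$ are defined on any given compact set for large $k$. They are uniformly quasisymmetric for the rescaled distances. They fix $0$ and send some point at distance one from $0$ to another such point. By (G1), (G2) and Arzelà–Ascoli, along a subsequence they converge locally uniformly to $F^{\pm1}$, where $F:G_x\to G_{f(x)}$ is a quasisymmetric homeomorphism.

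The horizontal differential of $F_k$ is
$$A_k=(r_k/\rho_k)\,A\circ\Phi_{x_k,r_k}=\lambda_kO_k,$$
with $O_k$ orthogonal. For $0\le\phi\in C_c(\mathbb R^n)$, (Q1) and (Q2) give
$$\int\phi\lambda_k^Q\,d\mu_k=\int\phi\circ F_k^{-1}\,d\mu'_k\longrightarrow\int\phi\circ F^{-1}\,d\hat\mu'=\int\phi\,|\det DF|\,d\hat\mu.\tag{3.1}$$
We may therefore assume that $A_k\rightharpoonup A_\infty$ in $L^Q_{loc}$.

For $l\le m$, the $l$-th coordinate of $F_k$ satisfies
$$X_i^kF_k^l=\sum_j(A_k)_{ji}\,(Y_j^ky_l)\circ F_k.$$
Since $Y_j^ky_l\to\delta_{jl}$ locally uniformly, we get $\hat X_iF^l=(A_\infty)_{li}$ in distributions. Thus $A_\infty$ is the horizontal differential of $F$.

Weak lower semicontinuity and (3.1) give $\|A_\infty\|^Q\le|\det DF|$ almost everywhere. By (2.1) and (Q2), $F$ is 1-quasiconformal. By (Q3), $A_\infty=\lambda_\infty O_\infty$ is constant, with $\lambda_\infty>0$ and $|\det DF|=\lambda_\infty^Q$.

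For the Hilbert–Schmidt norm $|\cdot|$, Hölder's inequality and (3.1) now give
$$\int\phi|A_k|^2d\mu_k\le m\Big(\int\phi\lambda_k^Qd\mu_k\Big)^{2/Q}\Big(\int\phi\,d\mu_k\Big)^{1-2/Q}\longrightarrow\int\phi|A_\infty|^2d\hat\mu.$$
Together with weak convergence, this shows that $A_k\to A_\infty$ strongly in $L^2_{loc}$. Since $W=A^T(Yv\circ f)$, it follows that
$$(r_k/\rho_k)\,W\circ\Phi_{x_k,r_k}\longrightarrow A_\infty^TYv(f(x))\quad\text{in }L^2_{loc}.$$
The limit is a nonzero constant. The sets $\Phi_{x_k,r_k}^{-1}(B(x_k,r_k))$ lie in a fixed compact set and contain $\Pi$. Hence the relative oscillations tend to zero. ∎

## 4. A regularity criterion for the $p$-Laplacian

Fix $p\ge2$ and put $a(\xi)=|\xi|^{p-2}\xi$.

**Theorem 4.1.** *Let $u=(u^\nu)$ be a continuous map from $U$ to a Euclidean space, with components in $W^{1,p}_{loc}$. Suppose that*
$$X^*a(Xu^\nu)=\beta^\nu(u)\,|Xu^\nu|^p\tag{4.1}$$
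*in distributions, where each $\beta^\nu$ is smooth on an open set containing $u(U)$. If each $Xu^\nu$ has vanishing relative oscillation, then $u$ is smooth.*

In Steps 1 and 2 we fix a component and write $W=Xu^\nu$. Set
$$\omega(x,r)=\sup\{\operatorname{osc}(W,B(y,t)):\ t>0,\ d(x,y)+t\le r\}.$$
This is nondecreasing in $r$ and tends to zero with $r$, locally uniformly in $x$.

### Step 1. Higher integrability

The following is a version of the Gurov–Reshetnyak lemma [GR]. We prove it by the John–Nirenberg stopping argument.

**Lemma 4.2.** *For each $q<\infty$ there are $\varepsilon_q,C_q>0$ such that, if $\omega(x,2r)\le\varepsilon\le\varepsilon_q$ and $B=B(x,r)$, then*
$$\|W-W_B\|_{q,B}\le C_q\,\varepsilon\,|W_B|.$$

*Proof.* We may assume $\varepsilon>0$. Call $D=B(z,t)$ *admissible* if $d(x,z)+2t\le2r$. For such $D$ we have $\operatorname{osc}(W,2D)\le\varepsilon$. For small $\varepsilon$, doubling then gives
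$$\|W-W_D\|_{1,2D}\le C\varepsilon|W_D|.\tag{4.2}$$

Put $\eta=L\varepsilon$, where $L$ is a large constant depending only on (G1). Define
$$E_k(D)=\{y\in D:|W(y)-W_D|>((1+\eta)^k-1)|W_D|\}.$$
Let $m_k$ be the supremum of $\mu(E_k(D))/\mu(D)$ over admissible $D$. We claim that $m_{k+1}\le m_k/2$.

Let $y\in E_{k+1}(D)$ be a Lebesgue point, and put $t_i=5^{-i}t/2$. By (4.2), the number $\|W-W_D\|_{1,B(y,t_i)}$ is at most $\eta|W_D|$ for $i=0$, provided $L$ is large. It exceeds $\eta|W_D|$ for large $i$. Let $D_y=B(y,t_i)$ for the first index at which it does so. Then $5D_y$ is admissible and
$$|W_{5D_y}-W_D|\le\eta|W_D|.\tag{4.3}$$

Choose disjoint balls $D_j$ among the $D_y$ such that the $5D_j$ cover almost all of $E_{k+1}(D)$. By (4.2), for large $L$,
$$\sum_j\mu(5D_j)\le\frac C{\eta|W_D|}\int_{2D}|W-W_D|\,d\mu\le\frac CL\mu(D)\le\frac12\mu(D).$$
On $E_{k+1}(D)\cap5D_j$, (4.3) gives
$$|W-W_{5D_j}|>((1+\eta)^k-1)(1+\eta)|W_D|\ge((1+\eta)^k-1)|W_{5D_j}|.$$
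So this set lies in $E_k(5D_j)$, and the claim follows.

Thus $m_k\le2^{-k}$. If $(1+\eta)^q\le3/2$, we conclude that
$$\frac{\|W-W_B\|_{q,B}^q}{|W_B|^q}\le\sum_{k\ge0}2^{-k}\big((1+\eta)^{k+1}-1\big)^q\le\eta^q\sum_{k\ge0}(k+1)^q(3/4)^k.\qquad∎$$

### Step 2. The gradient is Hölder continuous and nowhere zero

For $r/2\le t\le r$, doubling gives
$$|W_{B(x,t)}-W_{B(x,r)}|\le C\omega(x,r)\,|W_{B(x,r)}|.\tag{4.4}$$
Start at a radius below which $C\omega\le1/4$ and iterate. Since $5/4<\sqrt2$, we obtain
$$|W_{B(x,r)}|\le Cr^{-1/2}.\tag{4.5}$$

Fix a small ball $B=B(x,r)$, and write
$$\omega=\omega(x,2r),\qquad\Lambda=|W_B|,\qquad P=W_B/\Lambda,\qquad\tilde u=u^\nu/\Lambda.$$
By Lemma 4.2,
$$\|X\tilde u-P\|_{2p,B}\le C\omega.\tag{4.6}$$
Choose a function $\ell$, affine in the coordinates of $U$ and with bounded linear part, such that $X\ell(x)=P$ and $w=\tilde u-\ell$ has mean zero on $B$. Then $|X\ell-P|\le Cr$ on $B$.

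Since $|P|=1$, the symmetric matrix $S=Da(P)$ has eigenvalues in $[1,p-1]$. Also, for all $\xi$,
$$|a(\xi)-a(P)-S(\xi-P)|\le C(|\xi-P|^2+|\xi-P|^p).$$
This follows from Taylor's formula when $|\xi-P|\le1/2$, and from the growth of $a$ otherwise. By (4.6), we can therefore write
$$a(X\tilde u)=a(P)+SXw+R,\qquad\|R\|_{2,B}\le C(\omega^2+r).$$
Equation (4.1) becomes
$$X^*(SXw)=e-X^*R,\qquad e=\Lambda\beta^\nu(u)|X\tilde u|^p-X^*a(P).$$
The function $X^*a(P)$ is bounded. So (4.5) and (4.6) give $\|e\|_{2,B}\le Cr^{-1/2}$.

By (L1) there is $h$ with $X^*(SXh)=0$ and
$$r^{-1}\|w-h\|_{2,B}+\|X(w-h)\|_{2,B}\le C(\omega^2+r^{1/2}).$$
The Poincaré inequality for $w$ then gives $\|h\|_{2,B}\le Cr(\omega+r^{1/2})$. By (L2),
$$|X_iX_jh|\le Cr^{-1}(\omega+r^{1/2})\quad\text{on }B(x,\kappa r).$$
Consequently, for $0<\theta\le\min(\kappa,1/4)$,
$$\|X\tilde u-P-Xh(x)\|_{2,B(x,\theta r)}\le C\theta\omega+C_\theta(\omega^2+r^{1/2}),$$
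where $C$ is independent of $\theta$.

For fixed $\theta$ and small $r$, (4.6) shows that the mean of $X\tilde u$ on $B(x,\theta r)$ has norm at least $1/2$. First choose $\theta$ small, and then restrict $r$ so that $C_\theta\omega$ is small. We obtain
$$\operatorname{osc}(W,B(x,\theta r))\le\tfrac12\omega(x,2r)+Cr^{1/2},\tag{4.7}$$
uniformly for centres in compact sets.

Now suppose that $d(x,y)+t\le\theta\rho/4$. Apply (4.7) at $y$ with $r=t/\theta$. Since $d(x,y)+2r\le\rho$, we have $\omega(y,2r)\le\omega(x,\rho)$. Taking the supremum over $y$ and $t$ gives
$$\omega(x,\theta\rho/4)\le\tfrac12\omega(x,\rho)+C\rho^{1/2}.$$
Iteration yields $\omega(x,\rho)\le C\rho^\alpha$ for some $\alpha\in(0,1/2)$.

The relative errors in (4.4) are now uniformly summable over dyadic radii. Hence the means $W_{B(x,r)}$ are locally bounded and converge to a nonzero limit at every $x$. Moreover, $\|W-W_B\|_{1,B}\le Cr^\alpha$. Comparing means on overlapping balls shows that the limit is $\alpha$-Hölder for $d$. Thus $W$ has a Hölder continuous representative with no zeros.

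### Step 3. Smoothness

Shrink $U$ so that one $\alpha$ works for all components. We approximate $u$ to increasing order at each point by summing Taylor polynomials of dyadic corrections, as in perturbative proofs of Schauder estimates such as [Wa].

For $\sigma>0$, consider the following statement.

**$(P_\sigma)$** *For each compact $K\subset U$ there are $r_0,C>0$ and smooth maps $u_x$ on $B(x,r_0)$, for $x\in K$, whose derivatives of each order are bounded uniformly in $x$, such that*
$$\|u-u_x\|_{2,B(x,r)}+\|X(u-u_x)\|_{2,B(x,r)}\le Cr^\sigma\qquad(r\le r_0).$$

By Step 2, $u$ is locally Lipschitz for $d$ and $Xu$ is $\alpha$-Hölder. So $(P_\alpha)$ holds with $u_x$ affine.

**Claim.** *$(P_\sigma)$ implies $(P_\tau)$ for every non-integer $\tau\in(\sigma,\sigma+\alpha]$.*

By continuity, $u_x(x)=u(x)$ and $Xu_x(x)=Xu(x)$. Therefore
$$|X(u-u_x)|\le Cr^\alpha\quad\text{on }B(x,r).\tag{4.8}$$
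Decrease $r_0$, uniformly in $x$, so that on $B(x,r_0)$ both $Xu^\nu$ and $Xu_x^\nu$ stay within $|Xu^\nu(x)|/2$ of $Xu^\nu(x)$. Arrange also that $u$ and $u_x$ stay in a small ball about $u(x)$, inside a fixed compact subset of the domain of $\beta^\nu$.

Fix $\nu$, and put
$$w=u^\nu-u_x^\nu,\qquad S=Da(Xu_x^\nu),\qquad g=\beta^\nu(u_x)|Xu_x^\nu|^p-X^*a(Xu_x^\nu).$$
The families $S$ and $g$ are bounded in $C^\infty$, and $S$ is uniformly positive. Equation (4.1) reads
$$X^*(SXw)=g+e-X^*R,\qquad|R|\le C|Xw|^2,\quad|e|\le C(|u-u_x|+|Xw|).$$
By $(P_\sigma)$ and (4.8),
$$\|R\|_{2,B(x,r)}+r\|e\|_{2,B(x,r)}\le Cr^{\sigma+\alpha}\le Cr^\tau.$$

Let $r_j=2^{-j}r_0$ and $B_j=B(x,r_j)$. By (L1) there are solutions $h_j$ of $X^*(SXh_j)=g$ on $B_j$ with
$$r_j^{-1}\|w-h_j\|_{2,B_j}+\|X(w-h_j)\|_{2,B_j}\le Cr_j^\tau.\tag{4.9}$$
Set $b_0=h_0$, and $b_j=h_j-h_{j-1}$ on $B_j$ for $j\ge1$. For $j\ge1$, the function $b_j$ solves the homogeneous equation and $\|b_j\|_{2,B_j}\le Cr_j^{\tau+1}$. So (L2) gives
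$$\|b_j\circ\Phi_{x,r_j}\|_{C^l(\Pi)}\le C_l\,r_j^{\tau+1}.\tag{4.10}$$
This also holds for $j=0$, because $r_0$ is fixed.

Let $D=\lceil\tau\rceil$, so that $\tau<D<\tau+1$. Give the monomial $y^I$ the weight $\sum_js_jI_j$. Define $T_j$ by letting $T_j\circ\Phi_x$ be the sum of the terms of weight at most $D$ in the Taylor series of $b_j\circ\Phi_x$ at $0$. By (4.10), a term of weight $l$ has coefficient $O(r_j^{\tau+1-l})$. Hence $T=\sum_jT_j$ converges, and $T\circ\Phi_x$ is a polynomial with uniformly bounded coefficients.

Since $\Phi_{x,r_i}=\Phi_{x,r_j}\circ\delta_{r_i/r_j}$, Taylor's formula and (4.10) give
$$\|(b_j-T_j)\circ\Phi_{x,r_i}\|_{C^1(\Pi)}\le Cr_j^{\tau+1}(r_i/r_j)^{D+1}\qquad(j\le i),$$
$$\|T_j\circ\Phi_{x,r_i}\|_{C^1(\Pi)}\le Cr_j^{\tau+1}(r_i/r_j)^{D}\qquad(j>i).$$
Now $h_i-T=\sum_{j\le i}(b_j-T_j)-\sum_{j>i}T_j$. The two bounds form geometric series with ratios $2^{-(D-\tau)}$ and $2^{-(\tau+1-D)}$. Thus
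$$\|(h_i-T)\circ\Phi_{x,r_i}\|_{C^1(\Pi)}\le Cr_i^{\tau+1}.$$
In particular, $|h_i-T|+|X(h_i-T)|\le Cr_i^\tau$ on $B(x,\kappa r_i)$. Together with (4.9) and doubling, this proves $(P_\tau)$ with the approximants $u_x^\nu+T$ and the radius $\kappa r_0$. The claim follows.

Hence $(P_\sigma)$ holds for every $\sigma$. By (G1), the Euclidean ball of radius $\rho$ about $x$ lies in $B(x,C\rho^{1/s})$. Given $l$, take $\sigma$ large, and let $p_x$ be the ordinary Taylor polynomial of $u_x$ of degree $l$ at $x$. Then
$$\int_{|y-x|<\rho}|u-p_x|^2\,dy\le C\rho^{\,n+2l+2},$$
locally uniformly in $x$. Campanato's characterization of Hölder spaces [Ca] gives $u\in C^l$. This proves Theorem 4.1. ∎

### Proof of (b)⇒(c) in Theorem A

Near a point of $N$, choose coordinates $v=(v^1,\dots,v^n)$ such that every $Yv^\nu$ is nowhere zero. To do this, start with a chart in which $Yv^1\ne0$ and add a large multiple of $v^1$ to the other coordinates. Put $u=v\circ f$.

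For a test function $\psi$ on the source, $\psi\circ f^{-1}$ is a compactly supported $W^{1,Q}$ function. With $p=Q$, (Q1) and (Q2) give
$$\int\langle a(Xu^\nu),X\psi\rangle\,d\mu=\int Y^*a(Yv^\nu)\,(\psi\circ f^{-1})\,d\mu'=\int\big(Y^*a(Yv^\nu)\circ f\big)\,\lambda^Q\psi\,d\mu.$$
Since $|Xu^\nu|=\lambda\,|Yv^\nu|\circ f$, this is (4.1) with
$$\beta^\nu=\frac{Y^*a(Yv^\nu)}{|Yv^\nu|^Q}\circ v^{-1}.$$
By Proposition 3.1 and Theorem 4.1, $f$ is smooth. The same applies to $f^{-1}$. The conformality of $df$ holds almost everywhere, and hence everywhere by continuity. ∎

## 5. Integrable derivatives suffice

We prove (a)⇒(b). Let $f$ be weakly conformal, with $A=\lambda O$. We work in a small relatively compact open set.

For $z\in N$ put $u_z=d(z,f(\cdot))$. By Friedrichs mollification, $d(z,\cdot)$ is a locally uniform limit of smooth functions with horizontal gradients at most $1+o(1)$; see [HaK, §11]. Thus (1.1) gives $u_z\in W^{1,1}_{loc}$ and $|Xu_z|\le\lambda$.

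Let $\mathcal M_t$ be the centred maximal operator over radii at most $t$. The Poincaré inequality and the usual telescoping argument [HaK, Theorem 3.2], applied to the continuous function $u_{f(y')}$, give
$$d(f(y),f(y'))\le Ct\,\big(\mathcal M_{Ct}\lambda(y)+\mathcal M_{Ct}\lambda(y')\big),\qquad t=d(y,y').\tag{5.1}$$

**Approximate differentiation.** Let $x$ be a Lebesgue point of $A$ with $\lambda(x)>0$. Such points exist because $f$ is not locally constant. Put $F_r=\Psi_{f(x),r}^{-1}\circ f\circ\Phi_{x,r}$.

For fixed $R$, consider the points of $B(x,Rr)$ at which $\mathcal M_{2CRr}\lambda\le\lambda(x)+1$. For small $r$ this set contains $x$. Its complement in the ball has measure $o(r^Q)$, by the weak $(1,1)$ inequality for $|\lambda-\lambda(x)|$. By (5.1), $f$ is Lipschitz on it, with a constant independent of $r$ and $R$.

After rescaling, these sets become dense in the ball of radius $R$. By Arzelà–Ascoli, every sequence $r\to0$ therefore has a subsequence along which $F_r$ converges locally in measure to a Lipschitz map $F:G_x\to G_{f(x)}$ with $F(0)=0$.

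Passing to the limit in (1.1) gives
$$\hat X_i(\phi\circ F)=\sum_jA_{ji}(x)\,(\hat Y_j\phi)\circ F\qquad(\phi\in C_c^\infty).$$
The right side is continuous, so this holds along every integral curve. Hence $F(y\exp\xi)=F(y)\exp(A(x)\xi)$ for all $y$ and all horizontal $\xi$.

Horizontal exponentials generate both groups. So $F$ is a surjective graded homomorphism, determined by $A(x)$. The groups have equal dimension, so $F$ is an isomorphism, and it multiplies distances by $\lambda(x)$. Therefore $M$ and $N$ have the same Hausdorff dimension $Q$, and
$$\operatorname*{ap\,lim}_{y\to x}\frac{d(f(x),f(y))}{d(x,y)}=\lambda(x).\tag{5.2}$$

**The volume derivative.** Fix a small $c_0>0$. For $\Lambda\in2^{\mathbb Z}$ and $j\in\mathbb N$, let $E_{\Lambda,j}$ consist of the points $x$ with $\Lambda\le\lambda(x)<2\Lambda$ and the following property. For every $r<1/j$, the ratio in (5.2) lies in $[\Lambda/2,3\Lambda]$ on $B(x,r)$, outside a subset of relative measure at most $c_0$. By (5.2), these sets cover almost all of $\{\lambda>0\}$.

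Let $x,x'\in E_{\Lambda,j}$ with $r=d(x,x')<1/(2j)$. If $c_0$ is small in terms of (G1), some $y\in B(x',r/10)$ is non-exceptional for both $x$ and $x'$. Hence
$$d(f(x),f(x'))\ge\frac\Lambda2\cdot\frac{9r}{10}-3\Lambda\cdot\frac r{10}\ge\frac{\Lambda r}{10}.$$
The Popp measures are locally comparable to $Q$-dimensional Hausdorff measure. Splitting the sets $E_{\Lambda,j}$ into small disjoint pieces and using injectivity, we get
$$\int_E\lambda^Q\,d\mu\le C\mu'(f(E))$$
for all Borel sets $E$. Thus $\lambda\in L^Q_{loc}$ and $\lambda^Q\le CJ_f$.

Each $u_z$ is now a continuous $W^{1,Q}_{loc}$ function, so it has $\lambda$ as a $Q$-weak upper gradient. Using a countable dense set of points $z$ shows that $\lambda$ is a $Q$-weak upper gradient of $f$. By (Q4), $f$ is locally quasiconformal. Its horizontal differential is $A$ by (1.1), so it is locally 1-quasiconformal by (Q2). This completes the proof of Theorem A. ∎

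## 6. Proof of Theorem B

**Linear algebra.** A graded automorphism of $\mathbb H$ has the form $(z,t)\mapsto(Az,ct)$, where $A^TJA=cJ$, or equivalently $AJA^T=cJ$. Its Jacobian is $|c|^{k+1}$.

Since $(A^TA)J(A^TA)=c^2J$, the map $J$ exchanges the eigenspaces of $A^TA$ with eigenvalues $\sigma^2$ and $c^2/\sigma^2$. So the dilatation of $A$ is $\|A\|^2/|c|$. Also $E=E_++JE_+$, where $E_+$ is the top eigenspace of $A_0^TA_0$. In particular, $E=V$ when $k=1$.

**The affine map.** A homeomorphism $M\to M'$ induces an isomorphism $\Gamma\to\Gamma'$. By Malcev's theorem this extends to an automorphism $\varphi$ of $\mathbb H$, necessarily of the form $(z,t)\mapsto(A_0z,c_0t+l(z))$ with $l$ linear. By nondegeneracy of $\Omega$, we have $\varphi=gL(\cdot)g^{-1}$ for some $g\in\mathbb H$, where $L(z,t)=(A_0z,c_0t)$.

The map $F_0(x)=gL(x)$ satisfies $F_0(\gamma x)=\varphi(\gamma)F_0(x)$. It descends to a diffeomorphism $f_0$, which lies in the given homotopy class because $M'$ is aspherical. Write $K_0=K(f_0)$.

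**(i)** We use an averaged form of Grötzsch's length–area argument. Let $F$ be a $\varphi$-equivariant lift of $f$, and let $(A(x),c(x))$ be its differential. The function $\psi=\pi F-\pi F_0$ descends to $M$, and its horizontal differential is $A-A_0$. Left-invariant fields on $M$ are divergence-free, so $A$ has mean $A_0$. By change of variables, $|c|^{k+1}$ has mean $|c_0|^{k+1}$.

Since $\frac1{2q}+\frac1{2k+2}=1$, Hölder's inequality gives
$$(K_0|c_0|)^{1/2}=\|A_0\|\le(\|A\|)_M=\big(K_f^{1/2}|c|^{1/2}\big)_M\le\big((K_f^q)_M\big)^{1/(2q)}|c_0|^{1/2}.\tag{6.1}$$
This proves (i).

**(ii)** If $K(f)=K_0$, then (i) forces $K_f=K_0$ almost everywhere. Equality in (6.1) then forces $|c|=|c_0|$. Hence $\|A\|=\sigma:=\|A_0\|$ almost everywhere.

Let $e\in E_+$ be a unit vector and put $e'=A_0e/\sigma$. The function $\langle Ae,e'\rangle$ is at most $\sigma$ and has mean $\sigma$. Thus $Ae=\sigma e'$ and $A^Te'=\sigma e$ almost everywhere. It follows that
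$$AJe=\sigma^{-1}AJA^Te'=(c/\sigma)Je'.$$
Taking means shows that $c$ has mean $c_0$, so $c=c_0$ almost everywhere. Therefore $A=A_0$ on $E$.

The continuous function $\psi$ is consequently invariant under right translation by the group generated by $E\times\{0\}$. This group is $E\times\mathbb R$, since $\Omega(e,Je)\ne0$. So $\psi$ is a function on $V$ that is invariant under $E+\pi\Gamma$. By density it is constant, and $A=A_0$ on all of $V$.

Integrating along horizontal lines gives $F=hF_0$ for some $h\in\mathbb H$. Equivariance shows that $h$ commutes with $\Gamma'$, so $h$ is central. This proves (ii).

**(iii)** If $E+\pi\Gamma$ is not dense, there is a nonzero linear form $\ell$ with $\ell(\pi\Gamma)\subset\mathbb Z$ and $\ell|_E=0$. Write $\ell=\Omega(b,\cdot)$. Since $E$ is $J$-invariant, $b\in E^\perp$.

For a smooth 1-periodic function $\chi$, define
$$S_\chi(z,t)=(z,t)\cdot\big(\chi'(\ell(z))\,b,\ \chi(\ell(z))\big).$$
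This map commutes with $\Gamma$. Since $\ell(b)=0$, its inverse is $S_{-\chi}$. Scaling $\chi$ gives an isotopy to the identity. Direct substitution shows that it preserves the contact form $dt-\frac12\Omega(z,dz)$.

Its horizontal differential is
$$\xi\mapsto\xi+\chi''(\ell(z))\,\ell(\xi)\,b,$$
which is the identity on $E$ and preserves $E^\perp$. The spaces $A_0E$ and $A_0E^\perp$ are orthogonal, and the singular values of $A_0$ on $E^\perp$ lie strictly between its extreme ones. Hence $f_0\circ S_\chi$ has dilatation exactly $K_0$ everywhere whenever $\|\chi''\|_\infty$ is small. ∎
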